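# Light-likeness preservers and ovoids in large dimension, uniformly in the characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that the hyperbolic quadric $Q^+(2m+1,p^h)$ has no ovoid when $m\ge Ch$, whatever the prime $p$. We also prove nonexistence for $m\ge16\log_2p+60$, whatever $h$. Earlier results required $m$ to be at least of order $\sqrt p$. Consequently, over prime fields, Orel's classification of light-likeness preservers on finite Minkowski space holds in every dimension above an absolute constant.

## 1. Introduction

Let $q=p^h$ with $p$ prime. For $q\equiv3\pmod4$, finite Minkowski space is $\mathbb F_q^n$ with the form $(x,y)=x_1y_1-x_2y_2-\dots-x_ny_n$. Events $x,y$ are *light-like* if $(x-y,x-y)=0$.

Call $\Phi:\mathbb F_q^n\to\mathbb F_q^n$ a *preserver* if it maps distinct light-like events to distinct light-like events. Bijectivity is not assumed. Call $\Phi$ *standard* if
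$$\Phi(x)=aLx^\sigma+x_0,$$
where $a\ne0$, $\sigma$ is a field automorphism, and the matrix $L$ preserves the form or multiplies it by $-1$. Standard maps are preservers.

An *ovoid* of $Q^+(2m+1,q)$ is a set of $q^m+1$ pairwise non-orthogonal singular points.

### Previous results

The main theorem of Orel [1] shows that every preserver is standard if $4\mid n$, if $n\ge9$ is odd, and in certain cases with $n=7$. For $n\equiv2\pmod4$, $n\ge6$, it gives the same conclusion *provided that $Q^+(n-1,q)$ has no ovoid*. Ovoids are the real obstruction: for these $n$, nonstandard preservers exist exactly when $Q^+(n+1,q)$ has an ovoid (see [1] and [2, Theorem 3.11]).

Blokhuis and Moorhouse [3] proved that $Q^+(2m+1,p^h)$ has no ovoid if
$$p^m>\binom{p+2m}{2m+1}-\binom{p+2m-2}{2m+1}.$$
The right side is at least $(p/2m)^{2m}$, so this requires $2m>\sqrt p$. Arslan and Sin [4] sharpened the underlying rank bound, but their threshold is still of order $\sqrt p$. See [2, 5] for recent accounts. To my knowledge these are the best previous results, and no single $m$ was known for which ovoids are excluded in infinitely many characteristics.

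### New results

**Theorem 1.** *There is an absolute constant $C\ge4$ such that $Q^+(2m+1,p^h)$ has no ovoid if either*

*(a) $m\ge Ch$, or*

*(b) $m\ge16\log_2p+60$.*

Combining this with Orel's theorem, with $n=2m+2$ when $n\equiv 2\pmod 4$, gives the following.

**Theorem 2.** *Let $q=p^h\equiv3\pmod4$ and*
$$n\ge\min\{2Ch+2,\ 32\log_2p+122\}.$$
*Then every preserver of $\mathbb F_q^n$ is standard. In particular, this holds for all primes $q\equiv3\pmod4$ and all $n\ge2C+2$.*

I have not computed $C$, and I do not obtain a bound independent of both $p$ and $h$. The small open dimensions, such as $n=6$ and $n=10$, are not settled here.

Part (b) is proved in Section 3. Part (a) rests on the following sum-product theorem, proved in Section 4.

**Theorem 3.** *For every $\eta\in(0,1)$ there is $M$ with the following property. Let $V$ be a vector space of finite dimension at least $M$ over $\mathbb F_q$, $q=p^h$. Let $P\subseteq V$ with $|P|\ge|V|^{1/3}$, and let $K\ge\max\{M,h^{1/4}\}$. Suppose that*
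$$|P-tP|\le K|P|$$
*for at least $K^\eta$ values $t\in\mathbb F_q^*$, including $t=1$. Then there are a subfield $F$ and an $F$-subspace $W$ with $|W|\ge|V|^{1/5}$ such that*
$$|P+U|\le|F|^M|U|^{1/4}|P|\quad\text{for every $F$-subspace }U\le W.$$

In Section 5 we take the most additively structured large subset of the cone over an ovoid, and use Theorem 3 to find a more structured one. This contradiction proves (a).

Several ideas are borrowed. The passage from a biased inner product to additive structure is familiar from approximate duality [6]. The minimisation in Section 4 is modelled on Petridis [7] and on Gowers, Green, Manners and Tao [8]. Lemma 5 is a variant of Bourgain's Theorem C in [9], proved by the ratio-set method of Glibichuk and Konyagin [10].

## 2. Notation and quoted results

Logarithms are natural unless a base is shown. Write $\Delta A=A-A$ and $\Delta^2A=\Delta(\Delta A)$, and so on. The notation $tA$ always means a dilate. The energy $E(A)$ is the number of solutions of $a_1+a_2=a_3+a_4$ in $A$. By Cauchy–Schwarz, $|\Delta A|\ge|A|^4/E(A)$.

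We use these facts about finite nonempty subsets of abelian groups. For (S1)–(S3) see [11].

- **(S1)** $|A-C|\,|B|\le|A-B|\,|B-C|$.
- **(S2)** If $|\Delta A|\le K|A|$, then any sum of $j$ sets $\pm A$ has size at most $K^j|A|$. If $|A+B_i|\le K_i|A|$ for each $i$, then $|B_1+\dots+B_j|\le K_1\cdots K_j|A|$.
- **(S3)** If $|B-A|\le K|A|$, then at most $K$ translates of $\Delta A$ cover $B$.
- **(S4)** (Balog–Szemerédi–Gowers, in the form of [12].) If $E(A)\ge|A|^3/K$, then some $A'\subseteq A$ has $|A'|\ge\frac12K^{-1/2}|A|$ and $|\Delta A'|=O(K^4)|A'|$.
- **(S5)** (Ruzsa [13].) If $0\in A\subseteq\mathbb F_p^D$ and $|\Delta A|\le K|A|$, then $A$ generates a subgroup of size at most $K^2p^{K^4}|A|$.

We write $H$ for Shannon entropy, $I$ for mutual information and $\mathbf u_A$ for a uniform variable on $A$. The sum of $j$ independent copies of $X$ is $X^{(j)}$. The Ruzsa distance is
$$d(X;Y)=H(X-Y)-\tfrac12H(X)-\tfrac12H(Y),$$
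computed with independent copies. For (H1) and (H2) see [8, 14].

- **(H1)** The distance $d$ is symmetric and satisfies the triangle inequality. Also $|H(X)-H(Y)|\le2d(X;Y)$ and $d(X;-Y)\le3d(X;Y)$.
- **(H2)** For independent $X,Y,Z$, we have $0\le H(X+Y+Z)-H(X+Y)\le H(X+Z)-H(X)$. In particular $H(X^{(j)})$ is concave in $j$.
- **(H3)** [15, Proposition 1.4] For a homomorphism $\pi$,
$$d(X;Y)\ge d(\pi X;\pi Y)+\mathbb E_{x,y}\,d\big((X\mid\pi X=x);(Y\mid\pi Y=y)\big),$$
where $x,y$ are independent with the laws of $\pi X,\pi Y$.
- **(H4)** [15, Proposition 1.2] If $d(X;X)\le\kappa$, there is a set $S$ with $d(\mathbf u_S;X)\le6\kappa+\log2$ and $|\Delta S|\le4e^{12\kappa}|S|$.

**Set-up for Sections 3 and 5.** Suppose that $Q^+(2m+1,q)$ has an ovoid. Let $(V,Q)$ be the underlying quadratic space, with nondegenerate bilinear form $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$. Choose $N=q^m$ points of the ovoid, and let $\mathcal C$ be the set of nonzero vectors representing them. Then
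$$|V|=q^2N^2,\qquad|\mathcal C|=(q-1)N,$$
and two vectors of $\mathcal C$ are orthogonal exactly when they are proportional. Fix a nontrivial additive character $\psi$ of $\mathbb F_q$.

## 3. The logarithmic bound

**Lemma 4.** *Let $\emptyset\ne A\subseteq\mathbb F_p^D$. Suppose that every function $A\to\mathbb F_p$ is given by a polynomial of degree at most $r=\rho(p-1)$. Then*
$$\log_2\frac{|\Delta A|}{|A|}\ge\frac{\log|A|-2\sqrt{D\rho}}{\log p}-\frac{2\rho}{\log2}.$$

*Proof.* Identify the group algebra with $\mathbb F_p[z_1,\dots,z_D]/(z_1^p,\dots,z_D^p)$, so that $a$ corresponds to $e_a=\prod_i(1+z_i)^{a_i}$. Order monomials by degree and then lexicographically. Let $\mathcal S(A)$ be the set of exponents of the lowest monomials of nonzero elements of $\operatorname{span}\{e_a:a\in A\}$. Gaussian elimination gives $|\mathcal S(A)|=|A|$. The set $\mathcal S=\mathcal S(A)$ has three properties.

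1. Every $\alpha\in\mathcal S$ has degree $|\alpha|\le r$. Indeed, the coefficient of $z^\alpha$ in $\sum c_ae_a$ is $\sum_ac_a\prod_i\binom{a_i}{\alpha_i}$. If these vanish for all $|\alpha|\le r$, the hypothesis forces $c=0$.
2. $\mathcal S$ is closed under decreasing coordinates. Indeed, $(1+z_i)\partial/\partial z_i$ maps $e_a$ to $a_ie_a$. If $\alpha_i>0$, it turns a lowest term $z^\alpha$ into the lowest term $\alpha_iz^\alpha/z_i$.
3. $\mathcal S(-A)=\mathcal S$, since the substitution $z_i\mapsto(1+z_i)^{-1}-1=-z_i+\cdots$ preserves lowest monomials.

Lowest monomials multiply whenever their product is nonzero. Writing $\beta=\lceil\beta/2\rceil+\lfloor\beta/2\rfloor$, we get
$$|\Delta A|\ge\#\{\beta\in\{0,\dots,p-1\}^D:\lceil\beta/2\rceil\in\mathcal S\}.$$

Put $\theta=(p-1)/(p+1)$. For nonincreasing $g\ge0$,
$$\sum_{b=0}^{p-1}g(\lceil b/2\rceil)\ge g(0)+2\sum_{j\ge1}\theta^jg(j).$$
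It suffices to check this for $g=1_{[0,t]}$. There the left side is $\min\{2t+1,p\}$, and the claim follows from $1+2\sum_{j\ge1}\theta^j=p$.

Apply this in each coordinate. Let $s(\alpha)$ be the number of nonzero coordinates of $\alpha$, and let $\bar s$ be its mean on $\mathcal S$. Since $\theta^{p-1}\ge e^{-2}$, convexity gives
$$|\Delta A|\ge\sum_{\alpha\in\mathcal S}2^{s(\alpha)}\theta^{|\alpha|}\ge e^{-2\rho}2^{\bar s}|A|.$$
Convexity also gives
$$|A|p^{-\bar s}\le\sum_{|\alpha|\le r}p^{-s(\alpha)}=\sum_s\binom Ds\binom rsp^{-s}\le\sum_s\frac{(D\rho)^s}{(s!)^2}\le e^{2\sqrt{D\rho}}.$$
Eliminating $\bar s$ proves the lemma. ∎

**Proof of Theorem 1(b).** For $y\in\mathcal C$ we have $\sum_{x\in\mathcal C}\psi(\langle x,y\rangle)=q-N$. By Parseval, for $m\ge3$,
$$E(\mathcal C)\ge\frac{|\mathcal C|(N-q)^4}{q^2N^2}\ge\frac{|\mathcal C|^3}{q^4}.$$
Apply (S4) to the Cartesian power $\mathcal C^u$. This gives $A\subseteq\mathcal C^u$ with $|A|\ge\frac12q^{(m-2)u}$ and $|\Delta A|=O(q^{16u})|A|$.

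Given $y\in\mathcal C$, choose an $\mathbb F_q$-linear form $\ell$ with $\ell(y)\ne0$. Then $y$ is the only solution in $\mathcal C$ of $\langle x,y\rangle=0$ and $\ell(x)=\ell(y)$. These are $2h$ affine equations over $\mathbb F_p$, so the indicator of $y$ on $\mathcal C$ has degree at most $2h(p-1)$.

Hence Lemma 4 applies to $A$ with $\rho=2hu$ and $D=(2m+2)hu$. Dividing by $hu$ and letting $u\to\infty$ gives
$$16\log_2p\ge m-2-\frac{4\sqrt{m+1}}{\log p}-\frac4{\log2}.$$
If $m=16\log_2p+w$ with $w\ge0$, this implies $w\le7.8+5.8\sqrt{w+17}$. That is false for $w\ge60$. ∎

## 4. Sets that are almost invariant under many dilations

### 4.1. One dimension

**Lemma 5.** *Let $F$ be a finite field generated by a set $T\subseteq F^*$ with $1\in T$. Let $X$ be an $F$-valued random variable with $d(X;tX)\le\kappa$ for all $t\in T$. Then, with an absolute implied constant,*
$$\min\{\log|T|,\ H(X),\ \log|F|-H(X)\}=O(\kappa+1).$$

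*Proof.* Take $S$ from (H4). By (H1), both $|\log|S|-H(X)|$ and $d(\mathbf u_S;t\mathbf u_S)$ for $t\in T$ are $O(\kappa+1)$. A most likely value $x$ of $\mathbf u_S-t\mathbf u_S'$ therefore satisfies $|S\cap(x+tS)|\ge e^{-O(\kappa+1)}|S|$. Apply (S1) with this intersection as $B$. We obtain an integer $2\le L\le e^{O(\kappa+1)}$ with
$$|S-tS|\le L|S|\qquad(t\in T).$$

Call $s\ne0$ *tame* if $|S-sS|\le L^{O(1)}|S|$. By (S1), quotients and products of tame elements are tame. By (S2), $-1$ is tame, and a sum of boundedly many tame dilates of $S$ has size at most $L^{O(1)}|S|$. So nonzero differences of tame elements are tame. With $D=\Delta^2S$, a bounded number of these operations gives
$$|S+t(y-y')^{-1}D+D|\le L^{O(1)}|S|\qquad(t,y,y'\in T,\ y\ne y').\tag{1}$$

Put $n=L+1$. For $Y\subseteq T$, call $g\in\Delta S$ *$Y$-good* if $yg\in D$ for at least $|Y|/n^2$ elements $y\in Y$. By (S3), for each $t\in T$, any $n$ distinct elements of $S$ include two with $t(x-x')\in D$. By pigeonhole, any $n$ distinct elements of $S$ include two whose difference is $Y$-good.

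Let $c$ be a large absolute integer. We may assume $|S|\ge n$ and $|T|\ge n^2L^c$, since otherwise we are done. Then there is a $T$-good $g_0\ne0$, and so a set $Y\subseteq T$ with $|Y|=L^c$ and $g_0Y\subseteq D$. Define
$$R=\{g/(y-y'):g\text{ is $Y$-good},\ y,y'\in Y,\ y\ne y'\}.$$
This set contains $0$. If $\xi\notin R$, every fibre of the map $(x,y)\mapsto x+\xi y$ on $S\times Y$ has fewer than $n$ elements. Thus
$$|S+\xi Y'|\ge|S||Y'|/n\qquad(\xi\notin R,\ Y'\subseteq Y).\tag{2}$$

Now let $\xi=g/(y-y')\in R$ and $Y'=\{z\in Y:zg\in D\}$. Let $\xi'$ be $\xi+g_0$, or $t\xi$ with $t\in T$. Then $S+\xi'Y'$ lies in one of the sets in (1). Since $|Y'|\ge L^c/n^2$ and $c$ is large, (2) forces $\xi'\in R$.

So $R+g_0=R$ and $tR=R$ for $t\in T$. The translations preserving $R$ form a nonzero additive group closed under multiplication by $T$, which must be $F$. Hence $R=F$, and $|F|\le|\Delta S||Y|^2\le L^{O(1)}|S|$. ∎

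### 4.2. Proof of Theorem 3

Implied constants in this proof depend only on $\eta$.

Let $T_0$ be the given set of scalars. Choose a subfield $F$ maximising $|T_0\cap F|\,[\mathbb F_q:F]^{\eta/8}$, and put $T=T_0\cap F$. Then $|T|\ge K^\eta h^{-\eta/8}\ge K^{\eta/2}$, and
$$\text{each proper subfield of $F$ contains at most $2^{-\eta/8}|T|$ elements of $T$.}\tag{3}$$
Set
$$\lambda=\log|F|,\quad\tau=\log|T|,\quad k=2\tau/\eta,\quad\varepsilon=1/100,\quad n=\lceil\lambda/(\varepsilon\tau)\rceil.$$
Thus $\tau\le\lambda$, $\log K\le k$ and $nk=O(\lambda)$. Taking $M$ large makes $\tau$ as large as we wish. The symbol $\mathbb E_t$ denotes the average over $T$.

**Step 1. A variable whose linear combinations remain almost invariant.**

Let $\Gamma$ be a constant, specified below, and put $\alpha=k/(\Gamma\lambda)$. Define
$$f(X,X')=d(X;X')+\mathbb E_td(X;tX'),\qquad\Psi(X,X')=f(X,X')-\alpha H(X).$$
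By the triangle inequality, $\mathbb E_td(X;tX)\le f(X,X')$.

By compactness, choose $P$-valued variables $X,X'$ minimising $\Psi$. Comparison with two uniform variables gives $\Psi(X,X')\le2k-\alpha\log|P|$. Hence
$$H(X)\ge\log|P|-2\Gamma\lambda.\tag{4}$$

A *combination* is a variable $Z=s_1X_1+\dots+s_jX_j$, where $j\ge1$, $s_i\in F^*$, and the $X_i$ are independent copies of $X$. Let $Z'$ be the same expression in copies of $X'$.

Take $Z,X,Z',X'$ independent and $s\in F^*$. Apply (H3) to $(Z,X)$ and $t(Z',X')$, with $\pi(z,x)=z+sx$. Writing $X_y=(X\mid Z+sX=y)$ and $X'_{y'}=(X'\mid Z'+sX'=y')$, we obtain
$$f(Z+sX,Z'+sX')+\mathbb E_{y,y'}f(X_y,X'_{y'})\le f(Z,Z')+f(X,X').$$
Since $H(Z+sX)+\mathbb E_yH(X_y)=H(Z)+H(X)$, the same inequality holds with $\Psi$ in place of $f$.

The variables $X_y,X'_{y'}$ are $P$-valued, so minimality gives $\Psi(Z+sX,Z'+sX')\le\Psi(Z,Z')$. By induction, $\Psi(Z,Z')\le\Psi(X,X')$ for every combination. Therefore
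$$\mathbb E_td(Z;tZ)\le2k+\alpha\big(H(Z)-\log|P|\big).$$

Call a combination *admissible* if $H(Z)\le\log|P|+\Gamma\lambda$. By (H1) and (H2), an admissible $Z$ satisfies
$$\mathbb E_td(Z;tZ)\le3k,\quad d(Z;Z)\le6k,\quad H(Z^{(j)})\le H(Z)+18(j-1)k.\tag{5}$$

The variable $X$ is admissible. Each combination to which we apply (5) below has entropy at most $\log|P|+O(\lambda)$, with a constant independent of $\Gamma$. Each of these bounds uses (5) only for earlier combinations. We fix $\Gamma=O(1)$ larger than all these constants, so that all these combinations are admissible.

**Step 2. A combination with small conditional information.**

For a combination $Z$ and $r\ge0$, put
$$c_r(Z)=\mathbb E_tH(Z+tX^{(r)})-H(Z),$$
with independent summands. This is nonnegative and nondecreasing in $r$.

Take copies $Z_1,\dots,Z_n$ of $Z$, a copy $\xi$ of $X$, and a uniform $\mathbf t=(t_1,\dots,t_n)\in T^n$, all independent. Set
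$$Y_i=Z_i+t_i\xi,\qquad\mathbf Y=(Y_i)_i,\qquad S=\sum_iY_i,\qquad\mathcal I(Z)=I(\xi;\mathbf Y\mid S,\mathbf t).$$
We claim that some combination $Z$ satisfies
$$H(Z)\le\log|P|+O(\lambda),\qquad c_1(Z)\le3k,\qquad\mathcal I(Z)\le\varepsilon n\tau.\tag{6}$$

Let $r\ge1$. Take further independent copies $\xi_1,\dots,\xi_n$ of $X^{(r-1)}$, and put $\widetilde Y_i=Y_i+t_i\xi_i$ and $\widetilde S=\sum_i\widetilde Y_i$. For fixed $\mathbf t$, let $Z_{\mathbf t}$ be the combination $\sum_i(Z_i+t_i\xi_i)$. Then
$$\begin{aligned}
nH(Z)+nc_r(Z)&\ge H(\widetilde S\mid\mathbf t)+H(\widetilde{\mathbf Y}\mid\widetilde S,\mathbf t)\\
&\ge\mathbb E_{\mathbf t}H(Z_{\mathbf t})+H(\mathbf Y\mid S,\mathbf t)\\
&=\mathbb E_{\mathbf t}H(Z_{\mathbf t})+\mathcal I(Z)+nH(Z)-H(Z^{(n)}).
\end{aligned}$$
The first line is subadditivity. In the second line we conditioned the first term on $\xi$ and the second term on $\xi_1,\dots,\xi_n$.

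Put $g_{\mathbf t}=(H(Z_{\mathbf t})-H(Z^{(n)}))/n\ge0$. By (H2), the expected entropy increments from adding successive summands $t_i\xi_i$ to $Z^{(n)}$ are nonincreasing. So the $(n+1)$st increment is at most the mean of the first $n$, and
$$\mathbb E_{\mathbf t}c_{r-1}(Z_{\mathbf t})\le\mathbb E_{\mathbf t}g_{\mathbf t}\le c_r(Z)-\mathcal I(Z)/n.$$

Suppose that $Z$ is admissible, $c_r(Z)\le3k$ and $\mathcal I(Z)>\varepsilon n\tau$. Then some $\mathbf t$ satisfies
$$c_{r-1}(Z_{\mathbf t})+\frac{\varepsilon\tau}{6k}g_{\mathbf t}\le c_r(Z)-\frac{\varepsilon\tau}2.$$
For this $\mathbf t$ we have $g_{\mathbf t}=O(k)$. Hence $H(Z_{\mathbf t})\le H(Z)+O(nk)=H(Z)+O(\lambda)$ by (5).

Start with a fixed integer $r>6k/(\varepsilon\tau)=12/(\varepsilon\eta)$ and $Z=-X^{(r)}$. By (5), $H(Z)\le\log|P|+O(\lambda)$ and $c_r(Z)\le3k$. While $\mathcal I(Z)>\varepsilon n\tau$, replace $(Z,r)$ by $(Z_{\mathbf t},r-1)$. Each step lowers the nonnegative quantity $c_r(Z)$ by at least $\varepsilon\tau/2$. So the process stops after $O(1)$ steps with $r\ge1$, which proves (6).

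**Step 3. Many directions with large conditional entropy.**

Fix $Z$ as in (6). Let $\xi'$ be a conditionally independent copy of $\xi$ given $(\mathbf Y,\mathbf t)$, and put $\delta=\xi-\xi'$. Since $I(\xi;\mathbf Y\mid\mathbf t)\le nc_1(Z)$, (4) gives
$$H(\delta)\ge H(\xi\mid\mathbf Y,\mathbf t)\ge\log|P|-O(\lambda).\tag{7}$$

Let $\sigma=\sum_it_i\in F$. Given $\sigma$, the pair $(S,\xi)$ is independent of $\mathbf t$. Therefore
$$\begin{aligned}
I(\mathbf t;\delta)&\le I(\mathbf t;\sigma,S,\xi)+I(\mathbf t;\xi'\mid\sigma,S,\xi)\\
&\le\lambda+I(\xi';\mathbf t,\mathbf Y,\xi\mid\sigma,S)\\
&=\lambda+I(\xi;\mathbf t,\mathbf Y\mid\sigma,S)\\
&=\lambda+\mathcal I(Z)\le2\varepsilon n\tau.
\end{aligned}$$
The third line uses the definition of $\xi'$. As the $t_i$ are independent, some $i$ has
$$H(t_i\mid\delta)\ge(1-2\varepsilon)\tau.\tag{8}$$
Moreover $t_i\delta=Z_i^*-Z_i$, where $Z_i^*=Y_i-t_i\xi'$ has the same law as $Z$.

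Let $J=\lceil18k/(\varepsilon\tau)\rceil=O(1)$. By (5) for $Z^{(J)}$, we have $H(Z^{(2J)})-H(Z^{(J)})\le18k$. Concavity gives $H(Z^{(2J+1)})-H(Z^{(2J)})\le\varepsilon\tau$.

Let $G,G^*$ be copies of $Z^{(2J)}$, independent of each other and of everything above. Put $\Omega=G^*-G$. By (5), $H(\Omega)\le H(Z)+O(k)$, so $\Omega$ is an admissible combination. Data processing gives
$$H(\Omega+t_i\delta)-H(\Omega)\le I(G+Z_i,\,G^*+Z_i^*\,;\,Z_i,Z_i^*)\le2\varepsilon\tau.\tag{9}$$

For an $F$-subspace $U$ define
$$D(U)=H(\Omega+\mathbf u_U)-H(\Omega)=H(\Omega\bmod U)+\log|U|-H(\Omega).$$
Let $W$ be the $F$-span of all $v$ with $D(Fv)\le\lambda-\tau/2$.

For $v$ in the support of $\delta$, let $s_v=(t_i\mid\delta=v)$ and
$$e(v)=\big[\tau-H(s_v)\big]+\big[H(\Omega+s_vv)-H(\Omega)\big]\ge0.$$
By (8) and (9), $\mathbb Ee(\delta)\le4\varepsilon\tau$. For $v\ne0$ we have $H(\Omega+s_vv)\ge H(\Omega\bmod Fv)+H(s_v)$, and so $D(Fv)\le\lambda-\tau+e(v)$.

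Markov's inequality now gives $\Pr(\delta\notin W)\le8\varepsilon$. Hence
$$H(\delta)\le\log2+\log|W|+0.08\log|V|.$$
Compare this with (7). Since $|P|\ge|V|^{1/3}$ and $\log|V|\ge M\lambda$, we get $|W|\ge|V|^{1/5}$ for large $M$.

**Step 4. Applying the one-dimensional lemma along a flag.**

Take a longest chain of $F$-subspaces $0=W_0<W_1<\dots<W_s$ of $V$ with $\dim_FW_j=j$ and
$$\lambda/4\le D(W_j)-D(W_{j-1})\le\lambda-\tau/2\qquad(1\le j\le s).$$
We claim that $s=O(1)$. Assume $s\ge1$.

For each $j$, condition $\Omega\bmod W_{j-1}$ on $\Omega\bmod W_j=y$, and translate the result into $W_j/W_{j-1}\cong F$. Call this variable $\omega_{j,y}$. Then
$$\mathbb E_yH(\omega_{j,y})=\lambda-D(W_j)+D(W_{j-1})\in[\tau/2,\ 3\lambda/4].$$
Iterating (H3) and using (5) gives
$$\sum_{j=1}^s\mathbb E_{y,y'}f(\omega_{j,y},\omega_{j,y'})\le f(\Omega,\Omega)\le9k.$$
So some $\omega=\omega_{j,y}$ has $\mathbb E_{y'}f(\omega,\omega_{j,y'})\le\kappa:=9k/s$. By (H1),
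$$\mathbb E_td(\omega;t\omega)\le\kappa,\qquad d(\omega;\omega)\le2\kappa,\qquad\tau/2-2\kappa\le H(\omega)\le3\lambda/4+2\kappa.$$

Put $\gamma=(1-2^{-\eta/8})/2$. The set of $t\in T$ with $d(\omega;t\omega)\le\kappa/\gamma$ contains $1$ and has at least $(1-\gamma)|T|$ elements. By (3) it generates $F$. Lemma 5 gives $\tau=O(\kappa+1)$. Since $\tau$ is large and $k=O(\tau)$, this proves $s=O(1)$.

Now put $\phi(v)=D(W_s+Fv)-D(W_s)$. By (H2),
$$\phi(v)\le D(Fv),\qquad\phi(v+v')\le\phi(v)+\phi(v').$$
The chain cannot be extended, so $\phi$ takes no value in $[\lambda/4,\lambda-\tau/2]$. This interval contains $[\lambda/4,\lambda/2]$. It follows that $\{v:\phi(v)<\lambda/4\}$ is an $F$-subspace containing the generators of $W$.

For an $F$-subspace $U\le W$, adding its basis vectors one at a time and using (H2) gives
$$D(U)\le D(W_s+U)\le s\lambda+\tfrac14\log|U|.$$
The combination $\Omega$ has an $F^*$-multiple of $X$ as an independent summand. Using its admissibility and (4), we obtain
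$$H(X\bmod U)\le H(\Omega\bmod U)\le H(X)+O(\lambda)-\tfrac34\log|U|.$$
Thus some coset of $U$ contains a set $B\subseteq P$ with $|B|\ge|U|^{3/4}|F|^{-O(1)}$. Finally,
$$\frac{|P+U|}{|U|}\,|B|\le|P-B|\le K|P|\le|F|^{2/\eta}|P|.$$
This proves Theorem 3. ∎

## 5. Proof of Theorem 1(a)

Return to the set-up of Section 2. All implied constants in this section are absolute.

### 5.1. Difference sets of the cone admit few dilations

**Lemma 6.** *Fix $b\ge1$ and $\eta\in(0,1)$, and let $m/h$ be sufficiently large in terms of them. Suppose that $A\subseteq\mathcal C$ and $P=\Delta A$ satisfy $|A|\ge q^{-b}N$ and $|P|\le q^bN$. Then:*

*(i) $|\Delta P|\ge(m/20)^{1/4}|P|$.*

*(ii) For every $R\ge1$, at most $R^\eta$ scalars $t\ne0$ satisfy $|P-tP|\le R|P|$.*

*Proof.* We have $|P|\ge|A|\ge|V|^{1/3}$. Put $j=\lfloor m/5\rfloor$. Let $F$ be any subfield and $W$ any $F$-subspace with $|W|\ge|V|^{1/5}>q^{2j}$.

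Then $Q$ vanishes on some $F$-subspace $U\le W$ of dimension $j$. Indeed, suppose that it vanishes on $U$ of dimension $i<j$. A complement of $U$ in $W\cap U^\perp$ has size at least $|W|q^{-2i}>q^2$. On this complement, $Q$ is a system of $[\mathbb F_q:F]$ quadratic forms over $F$ in more than $2[\mathbb F_q:F]$ variables. Chevalley–Warning gives a nontrivial zero, which extends $U$.

Two vectors of $\mathcal C$ in the same coset of $U$ are orthogonal, and hence proportional. Since $P$ contains a translate of $A$ and $q\le|F|^h$,
$$|P+U|\ge|A||U|/q\ge|F|^{\,j-(2b+1)h}|P|.\tag{10}$$

For (i), put $K=|\Delta P|/|P|$, take $F=\mathbb F_p$, and let $W$ be the group generated by $P$. By (S5), $|W|\le p^{2K^4}|P|$. Then (10) gives $2K^4\ge j-(2b+1)h\ge m/10$.

If (ii) fails, then $|\Delta P|\le R^2|P|$ by (S1), so $R^2\ge(m/20)^{1/4}$ by (i). Theorem 3 therefore applies with $K=R^2$ and exponent $\eta/2$. Together with (10) it gives $j-(2b+1)h\le M+j/4$. This is false for large $m/h$. ∎

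### 5.2. Fourier estimates

For nonempty $A\subseteq\mathcal C$, let $\nu$ be the law of $a-a'$ for independent uniform $a,a'\in A$. For $v\in V$ and $t\in\mathbb F_q^*$ define
$$\widehat A(v)=\mathbb E_{a\in A}\psi(\langle a,v\rangle),\qquad\beta_t=\sum_x\nu(x)|\widehat A(tx)|^2,\qquad L=\max\Big\{1,\frac{qE(A)}{|A|^3}\Big\}.$$
Norms are taken with counting measure, and sums over $t$ run over $\mathbb F_q^*$. By the definition of $L$ and Parseval,
$$\|\nu\|_2^2\le\frac L{q|A|},\qquad\sum_v|\widehat A(v)|^4=|V|\,\|\nu\|_2^2\le\frac{LqN^2}{|A|}.\tag{11}$$
Let $S_t=\{x\in\Delta A:|\widehat A(tx)|^2\ge\beta_t/2\}$. Averaging and Cauchy–Schwarz give
$$\nu(S_t)\ge\beta_t/2,\qquad|S_t|\ge\frac{\beta_t^2q|A|}{4L}.\tag{12}$$

Two applications of Cauchy–Schwarz show that, whenever $|u|,|w|\le1$,
$$\big|\mathbb E_{a,a'\in A}\,u(a)w(a')\psi(t\langle a,a'\rangle)\big|\le\beta_t^{1/4}.\tag{13}$$
If $a,a',c\in A$ and $a+a'-c\in A$, then $\langle a,a'\rangle-\langle a,c\rangle-\langle a',c\rangle=0$. Detecting this equation with characters and applying (13) for each $c$ gives
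$$L\le1+\sum_t\beta_t^{1/4}.\tag{14}$$

Suppose that $|A|\ge2q^2$. Each $y\in\mathcal C$ is orthogonal to fewer than $q$ elements of $A$, so
$$\sum_t\widehat A(ty)=q\Pr_{a\in A}(\langle a,y\rangle=0)-1\le-\tfrac12.$$
Averaging over $y\in A$ and using (13) gives the first inequality below. Summing over the $N$ chosen points gives the second:
$$\sum_t\beta_t^{1/4}\ge\tfrac12,\qquad\sum_{v\in\mathcal C}|\widehat A(v)|\ge N/2.\tag{15}$$

### 5.3. Structured pieces

For $K\ge1$, call $A\subseteq\mathcal C$ a *$K$-piece* if
$$|A|\ge N/K\qquad\text{and}\qquad|\Delta^2A|\le KqN.$$
By (11), the set $P=\Delta A$ then satisfies
$$\frac{qN}{KL}\le|P|\le|\Delta P|\le KqN.\tag{16}$$

The next lemma is a large sieve inequality.

**Lemma 7.** *Let $A$ be a $K$-piece, $P=\Delta A$, $\beta_t>0$ and $0<\theta\le1$. Then $\{v:|\widehat A(v)|\ge\theta\}$ is covered by at most $16K^4L^3(\beta_t\theta)^{-4}$ translates of $t\Delta P$.*

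*Proof.* Choose a maximal family $v_1,\dots,v_r$ in this set whose pairwise differences lie outside $t\Delta P$. It suffices to bound $r$. Put
$$g(x)=\sum_{z\in\Delta P}|\widehat A(t(x-z))|^4.$$
For $x\in P$, the differences $x-z$ include all of $S_t$. So (11) and (12) give
$$\min_Pg\ge\frac{\beta_t^4q|A|}{16L},\qquad\sum_xg(x)\le KqN\cdot\frac{LqN^2}{|A|}.$$

The function $g$ is a linear combination of characters $\psi(\langle w,\cdot\rangle)$ with $w\in t\Delta P$. Hence the characters $\psi(\langle v_i,\cdot\rangle)$ are orthogonal for the weight $g$. Apply Bessel's inequality to the function equal to $\nu/g$ on $P$ and to $0$ elsewhere:
$$r\theta^4\le\sum_i|\widehat A(v_i)|^4\le\frac{\|\nu\|_2^2}{\min_Pg}\sum_xg(x)\le16KL^3\beta_t^{-4}(N/|A|)^3.$$
Since $N/|A|\le K$, the lemma follows. ∎

**Lemma 8.** *Fix $b\ge1$ and $\eta\in(0,1)$, and let $m/h$ be sufficiently large in terms of them. Every $K$-piece $A$ with $K\le q^b$ satisfies*
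$$K\ge m^{1/20},\qquad L\le K^\eta,\qquad\max_t\beta_t\ge K^{-\eta},\qquad|A|\le K^\eta N.$$

*Proof.* Put $P=\Delta A$, $\Lambda=2KL$ and $\rho=\eta/100$. Lemma 6 applies with $b+1$ in place of $b$, and with any fixed small exponent. We claim that for all $R\ge1$,
$$\#\{t:\beta_t\ge1/R\}\le(\Lambda R)^\rho,\qquad\#\{t:|A\cap tA|\ge|A|/R\}\le(\Lambda R)^\rho.\tag{17}$$

Suppose that $\beta_t,\beta_{t'}\ge1/R$. On $t'S_{t'}$ we have $|\widehat A|\ge(2R)^{-1/2}$. By (12), (16) and Lemma 7, some translate of $t\Delta P$ contains a set $B\subseteq t'P$ with $|B|\ge(\Lambda R)^{-O(1)}|P|$. By (S1), (S2) and (16),
$$|tP-t'P|\le\frac{|P-\Delta P|\,|\Delta P|}{|B|}\le(\Lambda R)^{O(1)}|P|.$$
Fixing $t$ and applying Lemma 6(ii) to the ratios $t'/t$ gives the first bound in (17).

Suppose next that $A'=A\cap tA$ has size at least $|A|/R$. Then $\Delta A'\subseteq P\cap tP$ and
$$|\Delta A'|\ge|A'|^4/E(A)\ge q|A|/(LR^4).$$
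So (S1) gives $|P-tP|\le|\Delta P|^2/|\Delta A'|\le(\Lambda R)^{O(1)}|P|$. Lemma 6(ii) gives the second bound in (17).

Integrating (17) over level sets yields
$$\sum_t\beta_t^{1/8}\le\Lambda^\rho\int_0^1x^{-8\rho}\,dx\le2\Lambda^\rho,\qquad\sum_t|A\cap tA|\le2\Lambda^\rho|A|.$$
By (14), $L\le3\Lambda^\rho$. By (15), $\max_t\beta_t\ge(4\Lambda^\rho)^{-8}$. The last sum counts ordered pairs of proportional vectors in $A$, so it is at least $|A|^2/N$. Hence $|A|\le2\Lambda^\rho N$.

From $\Lambda=2KL\le6K\Lambda^\rho$ we get $\Lambda\le36K^2$. Lemma 6(i) and (16) give
$$(m/20)^{1/4}\le K^2L\le36K^3.$$
For large $m$ this implies $K\ge m^{1/20}$, and then $4\Lambda^\rho\le K^{4\rho}$. All the assertions follow. ∎

The next lemma converts the conclusions of Lemma 8 back into a piece.

**Lemma 9.** *There is an absolute constant $c\ge1$ with the following property. If $A\subseteq\mathcal C$ and $J\ge2$ satisfy $|A|\ge N/4$, $L\le J$ and $\max_t\beta_t\ge1/J$, then $A$ contains a $J^c$-piece.*

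*Proof.* Fix $t$ with $\beta_t\ge1/J$. By (11) and (12),
$$\|\nu\|_2^2\le\frac{4J}{qN},\qquad|S_t|\le16J^3qN,\qquad\nu(S_t)\ge\frac1{2J}.$$
Let $S=\{x\in S_t:\nu(x)\ge(64J^4qN)^{-1}\}$. Then $\nu(S)\ge1/(4J)$, so $|S|\ge qN/(64J^3)$ by Cauchy–Schwarz.

Hölder's inequality, together with $\|\nu\|_{4/3}\le\|\nu\|_2^{1/2}$, gives
$$\frac{|S|}{2J}\le\sum_{x\in S}|\widehat A(tx)|^2=\sum_y\nu(y)\sum_{x\in S}\psi(t\langle x,y\rangle)\le\big(\|\nu\|_2^2\,|V|\,E(S)\big)^{1/4}.$$
Thus $E(S)\ge2^{-12}J^{-8}|S|^3$. By (S4) and (S2), some $S'\subseteq S$ has
$$|S'|\ge J^{-O(1)}qN,\qquad|\Delta^2S'|\le J^{O(1)}qN.$$
The definition of $S$ gives $\nu(S')\ge J^{-O(1)}$. Hence $|A\cap(a'+S')|\ge J^{-O(1)}|A|$ for some $a'\in A$. This intersection is the required piece. ∎

### 5.4. The contradiction

With $c$ from Lemma 9, fix the absolute constants
$$b=70(16c+1),\qquad\eta=\frac1{280c}.$$
Let $m/h$ be sufficiently large. In particular, Lemma 8 applies with these parameters.

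The whole cone $\mathcal C$ has $L\le q$. By (15) it also has $\max_t\beta_t\ge(2q)^{-4}\ge q^{-8}$. So Lemma 9 provides a $q^{8c}$-piece.

Let $K\le q^{8c}$ be the least number for which a $K$-piece $A$ exists. The minimum is attained because $\mathcal C$ is finite. By Lemma 8, $K\ge m^{1/20}$ is large, $L\le K$, and $\beta_t\ge1/K$ for some $t$.

Put $P=\Delta A$ and, for $0<\theta\le1$,
$$Y_\theta=\{v\in\mathcal C:|\widehat A(v)|\ge\theta\}.$$
By Lemma 7, at most $16K^{11}\theta^{-4}$ translates of $t\Delta P$ cover $Y_\theta$. By (16) and (S2), $|\Delta^3P|\le K^{24}|P|\le K^{25}qN$. Therefore
$$|\Delta^2Y_\theta|\le2^{16}K^{69}\theta^{-16}qN\le(K/\theta)^{70}qN.$$
So $Y_\theta$ is a $(K/\theta)^{70}$-piece whenever $|Y_\theta|\ge N/4$.

For $\theta\ge1/(Kq)$ we have $(K/\theta)^{70}\le q^b$. Either $|Y_\theta|<N/4$ or Lemma 8 applies to $Y_\theta$, and in both cases
$$|Y_\theta|\le(K/\theta)^{1/4}N.$$
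For smaller $\theta$ we use $|Y_\theta|\le qN$. It follows that
$$\int_0^{1/K}|Y_\theta|\,d\theta\le\frac NK+\frac{4N}{3\sqrt K}\le\frac N4.$$
On the other hand, (15) says that $\int_0^1|Y_\theta|\,d\theta\ge N/2$. Since $|Y_\theta|$ is nonincreasing in $\theta$, we conclude that $|Y_{1/K}|\ge N/4$.

Thus $Y_{1/K}$ is a $K^{140}$-piece. By Lemma 8, it satisfies the hypotheses of Lemma 9 with
$$J=K^{140\eta}=K^{1/(2c)}\ge2.$$
It therefore contains a $K^{1/2}$-piece, contradicting the minimality of $K$.

Hence no ovoid exists once $m/h$ exceeds an absolute constant. This proves Theorem 1(a), and completes the proofs of Theorems 1 and 2. ∎
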